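\documentclass[reqno]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ent}{ent}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\numberwithin{equation}{section}

\begin{document}

\title[Local statistics of the six-vertex model]{Integral formulas for the
local statistics of the tilted six-vertex model and of alternating sign matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all weights in the disordered phase of the six-vertex model, and all edge
densities in $(0,1)$ other than $1/2$, we construct a translation invariant
Gibbs measure in which every finite pattern has a probability given by an
explicit multiple integral. At the ice point these are the unique ergodic Gibbs
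measures with the given densities. As a consequence, we compute the limiting
frequency of every local pattern throughout the liquid region of a large
uniformly random alternating sign matrix. The construction embeds a finite piece
of the lattice in a much larger lattice with other spectral parameters, for which
the Bethe roots are known.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Multiple integrals for the six-vertex model with domain wall boundary
conditions, such as those studied by Cantini, Colomo and Pronko \cite{CCP}, are
meant to describe the model on a large lattice. They led to the prediction of the
arctic curve \cite{CP}. At the ice point, where the configurations are uniformly
random alternating sign matrices (ASMs), the arctic curve \cite{A}, its
fluctuations \cite{Li,Liao} and the limit shape \cite{BO} are now established.

A further question is what the model looks like near a point inside the arctic
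curve. One expects a translation invariant Gibbs measure, selected from a
two-parameter family by the slope of the limit shape. For free fermions these
measures are given by determinants \cite{CEP,KOS}. For interacting weights,
multiple integrals were found at zero slope \cite{JMMN,JM} and for the XXZ chain
in a magnetic field \cite{KMT00}. The latter covers a curve in the square of
slopes. A general slope requires a transfer matrix with a horizontal field, whose
Bethe roots lie on an implicitly defined complex arc. This arc has been used to
study the free energy and the stiffness \cite{GBDJ}, and it was controlled
rigorously at the ice point in \cite{BO}. We know of no earlier formula for the
local statistics at a general slope.

Here we give such a formula for all $-1<\Delta<1$ (Theorem~\ref{main}), and deduce
the bulk local statistics of ASMs (Theorem~\ref{asm}). We start from a cylinder
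\emph{without} horizontal field, insert two finite bundles of lines, and let them
cross. The weights in the crossing region depend only on the difference of the
two spectral parameters. Their sum is free, and it supplies the missing second
parameter of the slope.

The idea of embedding one lattice in another is Baxter's $Z$-invariance \cite{B}.
The integral for the density matrix on a line is due to Kitanine, Maillet and
Terras \cite{KMT00}; we rederive it by their method in the range needed here.
What we add is a version of that integral for two-dimensional patterns, the proof
that it defines Gibbs measures, and the determination of their slopes.

\section{Preliminaries}

An edge is \emph{occupied} (state $1$) if its arrow points right or up, and
\emph{empty} (state $0$) otherwise. The west and south edges of a vertex are its
\emph{incoming} edges, and the other two are \emph{outgoing}. The two pairs carry
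equally many occupied edges. The weight is $a$ if all four states agree, $b$ if a
single path goes straight, and $c$ if a single path turns. In the disordered
phase, up to a common factor,
\begin{equation}\label{abc}
a=\sin(u+\gamma),\qquad b=\sin u,\qquad c=\sin\gamma,\qquad \Delta=\cos\gamma,
\end{equation}
where $0<\gamma<\pi$ and $0<u<\delta:=\pi-\gamma$. The ice point is
$u=\gamma=\pi/3$.

The height function lives on faces. It increases by the state of the edge crossed
in a step to the right or downwards. The \emph{slope} $(s,t)$ of a translation
invariant measure consists of the probabilities that a vertical and a horizontal
edge are occupied. A measure is \emph{Gibbs} if, given everything outside a
rectangle and its external edges, the configuration $\omega$ inside has
probability proportional to the product $w(\omega)$ of its vertex weights.

We use the functions
\begin{equation}
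f(\lambda,\mu)=\frac{\sin(\lambda-\mu+\gamma)}{\sin(\lambda-\mu)},\qquad
\begin{aligned}
\varphi(\lambda)&=\cot\lambda-\cot(\lambda+\gamma),\\
K(\lambda)&=\cot(\gamma+\lambda)+\cot(\gamma-\lambda).
\end{aligned}
\end{equation}
Let $J=(-\delta/2,\delta/2)$. For $B>0$ let
$\Gamma=\{\delta/2+\rmi x:|x|\le B/2\}$, oriented upwards. For $v\in J$ define $G$
and $p_B$ by
\begin{equation}\label{G}
\begin{gathered}
G(\lambda,v)-\int_\Gamma K(\lambda-\mu)G(\mu,v)\frac{\rmd\mu}{2\pi\rmi}
=\varphi(\lambda-v),\\
p_B(v)=\int_\Gamma G(\lambda,v)\frac{\rmd\lambda}{2\pi\rmi}.
\end{gathered}
\end{equation}
For $0<y<\pi$ put
\begin{equation}\label{S}
S_y(x)=\operatorname{Re}\cot(y+\rmi x)=\frac{\sin 2y}{\cosh2x-\cos2y},\qquad
\int_{\mathbb R}S_y(x)\frac{\rmd x}{2\pi}=\frac12-\frac y\pi .
\end{equation}
Since $K(\rmi x)=2S_\gamma(x)$, the integral operator in \eqref{G} has norm at most
$|1-2\gamma/\pi|<1$ on bounded functions. Hence $G$ is given by a convergent
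Neumann series, and it is holomorphic near $\Gamma\times J$. We write $Z(x)$ for
the solution of the same equation with right-hand side $1$, evaluated at
$\delta/2+\rmi x$. It is real and even.

Let $R(\lambda)$ be the matrix from incoming to outgoing states with the weights
\eqref{abc} at $u=\lambda$. It satisfies the Yang--Baxter equation, and it is
invertible if $\sin(\gamma+\lambda)\sin(\gamma-\lambda)\ne0$. A row of $L$ vertices
with inhomogeneities $\xi_1,\dots,\xi_L$, numbered from the left, has the monodromy
matrix
\[
T(\lambda)=\operatorname{diag}(1,e^{LH})\,
R_{0L}(\lambda-\xi_L)\cdots R_{01}(\lambda-\xi_1).
\]
The transfer matrix is $\mathsf t=T_{00}+T_{11}$. We take $H=0$ unless stated
otherwise. When all weights are positive, $\mathsf t$ is irreducible on the sector
with $n$ occupied edges, so it has simple positive left and right Perron vectors
there.

For $X=\{\lambda_1,\dots,\lambda_n\}$ set
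$\mathbb B(X)=\prod_jT_{01}(\lambda_j)|0\rangle$ and
$\tilde{\mathbb B}(X)=\langle0|\prod_jT_{10}(\lambda_j)$. Put
$\alpha(\lambda)=\prod_k\sin(\lambda-\xi_k+\gamma)$,
$\beta(\lambda)=e^{LH}\prod_k\sin(\lambda-\xi_k)$, and
\begin{equation}\label{aux}
\fa(\lambda)=\frac{\beta(\lambda)}{\alpha(\lambda)}\prod_{j=1}^n
\frac{\sin(\lambda-\lambda_j+\gamma)}{\sin(\lambda-\lambda_j-\gamma)},\qquad
\Lambda_+(\lambda)=\alpha(\lambda)\prod_{j=1}^nf(\lambda_j,\lambda).
\end{equation}
If the $\lambda_j$ are distinct and satisfy the Bethe equations
$\fa(\lambda_j)=-1$, both vectors satisfy the eigenvalue equation of $\mathsf t$
with eigenvalue $\Lambda=\Lambda_+(1+\fa)$, see \cite{KBI}.

\begin{proposition}[\cite{DKKMT}, see also \cite{K}]\label{cond}
The function $G(\cdot,0)$ is positive on $\Gamma$, and $B\mapsto p_B(0)$ is a
homeomorphism from $(0,\infty)$ onto $(0,1/2)$. Let all $\xi_k=0$, let $L\to\infty$
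through even values, and let $n/L\to p_B(0)$. For large $L$ the right Perron vector
is proportional to $\mathbb B(X)$, with $n$ distinct Bethe roots on the line
$\operatorname{Re}\lambda=\delta/2$. Their largest distance from $\Gamma$ tends to
zero, and for continuous $g$
\begin{equation}\label{riemann}
\frac1L\sum_jg(\lambda_j)\to
\int_\Gamma g(\lambda)G(\lambda,0)\frac{\rmd\lambda}{2\pi\rmi}.
\end{equation}
\end{proposition}

Unless stated otherwise, $L\to\infty$ refers to a sequence of this kind.

\section{Local correlation functions}

Consider $m$ lines with parameters $v_1,\dots,v_m\in J$, and two total orders
$\prec$, $\prec'$ on them. Let $\tau,\sigma\in\{0,1\}^m$ each contain $r$ ones.
Attach variables $z_1,\dots,z_r$ to the lines with $\tau_j=1$, in
\emph{decreasing} order for $\prec$. Attach $z_{r+1},\dots,z_m$ to the lines with
$\sigma_j=0$, in \emph{increasing} order for $\prec'$. If $z_i$ is attached to
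line $j$, put
\begin{equation}\label{F}
F_i(z)=\begin{cases}
\prod_{l\prec j}\sin(v_l-z-\gamma)\prod_{l\succ j}\sin(v_l-z),& i\le r,\\[2pt]
\prod_{l\prec' j}\sin(v_l-z+\gamma)\prod_{l\succ' j}\sin(v_l-z),& i>r.
\end{cases}
\end{equation}
With $\mathcal V(v)=\prod_{l<k}\sin(v_k-v_l)$, define
\begin{multline}\label{I}
I_{\tau\sigma}(\prec,\prec')=
\int_{\Gamma^r}\int_{C_{r+1}-\Gamma}\cdots\int_{C_m-\Gamma}
\frac{\det_{1\le i,l\le m}[G(z_i,v_l)]}{\mathcal V(v)}\\
\times\frac{\prod_{i=1}^mF_i(z_i)}{\prod_{1\le i<k\le m}\sin(z_i-z_k+\gamma)}\,
\frac{\rmd^mz}{(2\pi\rmi)^m}.
\end{multline}
The contours use small radii $0<\varepsilon_1<\dots<\varepsilon_m<\varepsilon$.
The contour $C_i$ consists of anticlockwise circles of radius $\varepsilon_i$ about
the distinct values among the $v_l$. \emph{On these circles $G(z,v)$ stands for
$1/\sin(z-v)$.} The segment $\Gamma$ is indented by a semicircle of radius
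$\varepsilon$ about $\delta/2$. We regard $I(\prec,\prec')$ as a matrix, with zero
entries when $\tau$ and $\sigma$ contain different numbers of ones.

Call the parameters \emph{generic} if they are distinct, no difference $v_l-v_k$
equals $\gamma$, and no $v_l$ equals $\delta/2-\gamma$.

\begin{lemma}\label{reg}
The integral \eqref{I} is real analytic in $v\in J^m$. For distinct parameters,
real or close to $J$, each integration over $C_i$ amounts to summing the residues
at $z_i=v_1,\dots,v_m$. After that the indentation can be removed.
\end{lemma}

\begin{proof}
Fix the contours at some point of $J^m$ and vary $v$ nearby. The determinant is
divisible by $\mathcal V(v)$. A factor $\sin(z_i-z_k+\gamma)$ can be close to zero
only if $z_i$ is on a circle about some $v_*$ and $z_k$ is near $v_*+\gamma$. In
that case $|z_k-v_*-\gamma|>\varepsilon_i$. So the integral is holomorphic in $v$,
and the pole $z_i=z_k-\gamma$ lies outside $C_i$.

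Now take residues in the order $i=r+1,\dots,m$. A nonzero residue at $z_i=v_l$
requires that $l$ not come after the line of $z_i$. Then $F_k$ contains
$\sin(v_l-z_k+\gamma)$ for every $k>i$, which cancels the pole at
$z_k=v_l+\gamma$. This proves the second statement. It also shows that the
functions defined with different contours agree.
\end{proof}

Now fix $B>0$ and $|\theta|<\delta-u$. Assign the parameters
\begin{equation}
v_-=\frac{\theta-u}2\in J,\qquad v_+=\frac{\theta+u}2\in J
\end{equation}
to all vertical and all horizontal lines, respectively. A rectangle with $k$ rows
and $k'$ columns has $m=k+k'$ lines, each with one incoming and one outgoing
external edge. Walk from its south-east corner to its north-west corner. Let
$\prec_\tin$ be the order in which the lines are met along the south and west
sides, and $\prec_\tout$ the order along the east and north sides.

\begin{theorem}\label{main}
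There is a translation invariant Gibbs measure $\mu_{B,\theta}$ for the weights
\eqref{abc} with the following property. A configuration $\omega$ on a
$k\times k'$ rectangle, with incoming external states $\tau$ and outgoing external
states $\sigma$, has probability
\begin{equation}\label{prob}
\mu_{B,\theta}(\omega)=\frac{w(\omega)}{a^{kk'}}\,
I_{\tau\sigma}(\prec_\tin,\prec_\tout).
\end{equation}
Almost every ergodic component of $\mu_{B,\theta}$ has slope
$(p_B(v_-),p_B(v_+))\in(0,1)^2$. Every slope in $(0,1/2)^2$ is obtained for some
$(B,\theta)$.
\end{theorem}

Reflecting the arrow configuration in a vertical or horizontal axis exchanges $a$
with $b$, and replaces $t$ by $1-t$ or $s$ by $1-s$. The theorem therefore covers
all $(s,t)\in(0,1)^2$ with $s,t\ne1/2$.

For example, take a single vertex whose south and east edges are occupied. After
the residues are evaluated, its probability is
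\begin{multline}\label{Pc}
P_c=\frac c{ab}\int_\Gamma\sin(v_+-z)\Bigg\{
\frac{c\,G(z,v_-)}{\sin(z-v_++\gamma)}-\frac{a\,G(z,v_+)}{\sin(z-v_-+\gamma)}\\
-\int_\Gamma\frac{\sin(v_+-z'+\gamma)}{\sin(z-z'+\gamma)}
\det\begin{bmatrix}G(z,v_-)&G(z,v_+)\\G(z',v_-)&G(z',v_+)\end{bmatrix}
\frac{\rmd z'}{2\pi\rmi}\Bigg\}\frac{\rmd z}{2\pi\rmi}.
\end{multline}
For $\gamma=\pi/2$, $u=\pi/4$ and $B\to\infty$ the integrals are elementary and
give $\frac12-\frac38+\frac18=\frac14$. This agrees with the probability that a
given face is flippable in a uniform dimer covering of $\mathbb Z^2$.

We turn to the ice point. Let $\ent(\nu)$ be the entropy per vertex of a
translation invariant measure $\nu$. Let $e(s,t)$ be its supremum over measures of
slope $(s,t)$. We use two known results.

\begin{proposition}[\cite{S}; see also \cite{LT} and {\cite[Theorem 2.6]{BO}}]
\label{shef}
The function $e$ is continuous and concave on $[0,1]^2$, and strictly concave in
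the interior. At the ice point, every interior slope has exactly one ergodic Gibbs
measure. It is the only ergodic measure of that slope with entropy $e(s,t)$.
\end{proposition}

Entropy is the average of the entropies of the ergodic components. By strict
concavity, this measure is thus the only maximizer among all translation invariant
measures of its slope.

ASMs of size $N$ correspond to configurations on the $N\times N$ lattice whose
external edges are empty on the north and west sides and occupied on the other two.
The entries $\pm1$ are the two kinds of vertices of weight $c$. Let $x$ and $y$ be
the column and row numbers divided by $N$. The north-west quarter of the liquid
region is
\[
U=\{(x,y)\in(0,\tfrac12)^2:\ x^2+y^2-xy-x-y+\tfrac14<0\}.
\]
With $Z$ taken at $\gamma=\pi/3$, put
\begin{gather*}
\ell(z)=\frac{\sqrt3}{4\pi\cosh\frac z2\,(2\cosh\frac z2+\sqrt3)},\qquad
\mathcal P(B,\eta)=\int_{-B}^B\ell(z+\rmi\eta)Z(z/2)\,\rmd z,\\
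\Psi_{x,y}(B,\theta)=x\mathcal P(B,\theta-\tfrac{2\pi}3)
+y\mathcal P(B,\theta+\tfrac{2\pi}3)+(x+y-1)\mathcal P(B,\theta).
\end{gather*}
(In \cite{BO}, $1+\mathcal P$ is written as a ratio of two Fredholm determinants
whose operators differ by rank one.)

\begin{proposition}[{\cite[Theorems 1.1, 2.6, 5.6]{BO}}]\label{shape}
The rescaled height of a uniform ASM converges uniformly, in probability, to a
function $\mathfrak h$, and
$N^{-2}\log\#\mathrm{ASM}_N\to\int_{[0,1]^2}e(\nabla\mathfrak h)$. For $(x,y)\in U$
the function $\Psi_{x,y}$ has a unique stationary point $(B(x,y),\theta(x,y))$
with $B>0$, $|\theta|<\pi/3$. This point is nondegenerate, and the stationary value
is $\mathfrak h(x,y)$.
\end{proposition}

\begin{theorem}\label{asm}
At the ice point, $\mu_{B,\theta}$ is the unique ergodic Gibbs measure of its
slope. Let $O$ be a function of finitely many edges, and let $O_{ij}$ be its value
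on a uniform ASM of size $N$ seen from column $i$ and row $j$. For every continuous
$g$ with compact support in $U$,
\begin{equation}\label{lln}
\frac1{N^2}\sum_{i,j}g\Big(\frac iN,\frac jN\Big)O_{ij}\to
\int_Ug(x,y)\,\mu_{B(x,y),\theta(x,y)}(O)\,\rmd x\,\rmd y
\end{equation}
in probability. In particular, the limiting density of entries $-1$ at $(x,y)$ is
\eqref{Pc} with $u=\gamma=\pi/3$, $B=B(x,y)$ and $\theta=\theta(x,y)$.
\end{theorem}

The other three quarters follow by reflection. The coordinates $(B,\theta)$ also
match those of the limit shapes announced for other weights in \cite{Bu}.

\section{Density matrix and exchange relation}

We first extend Proposition~\ref{cond} to a few inhomogeneous columns and a weak
field. Put $\rho_L=L^{-1}\fa'/\fa$, and introduce the Gaudin matrix
\[
\mathcal M_{jk}=L\rho_L(\lambda_j)\delta_{jk}-K(\lambda_j-\lambda_k).
\]

\begin{lemma}\label{pert}
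Let a fixed number of the $\xi_k$ lie in a fixed compact subset of $J$, and let
the others vanish. There are $H_0,C>0$ such that, for large $L$ and complex
$|H|\le H_0$, the Bethe equations have a solution with distinct roots, holomorphic
in $H$. Each root is within $C(|H|+L^{-1})$ of the corresponding root in
Proposition~\ref{cond}, and $\|\mathcal M^{-1}\|_\infty\le C/L$. For real $H$, the
vectors $\Omega=\mathbb B(X)$ and $\tilde\Omega=\tilde{\mathbb B}(X)$ are nonzero
multiples of the Perron vectors of $\mathsf t(\delta/2)$.
\end{lemma}

For these vectors, at $H=0$, define the matrix
\begin{equation}\label{DL}
(D_L)_{\tau\sigma}=
\frac{\tilde\Omega\,T_{\tau_m\sigma_m}(v_m)\cdots T_{\tau_1\sigma_1}(v_1)\,\Omega}
{\Lambda(v_1)\cdots\Lambda(v_m)\;\tilde\Omega\Omega}.
\end{equation}
Suppose that the first $m$ columns, read from left to right, have inhomogeneities
$v_m,\dots,v_1$. By the solution of the quantum inverse problem \cite{KMT99}, the
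product of monodromy entries in \eqref{DL} then equals
$(|\sigma\rangle\langle\tau|\otimes1)\prod_l\mathsf t(v_l)$. Hence
\begin{equation}\label{inv}
D_L=\frac{\tr'(\Omega\tilde\Omega)}{\tilde\Omega\Omega},
\end{equation}
where $\tr'$ is the trace over the other $L-m$ columns.

Write $D=I(<,<)$ for the integral \eqref{I} with both orders equal to the natural
one.

\begin{proposition}\label{limit}
We have $D_L\to D$ as $L\to\infty$ in each of two cases:
\begin{itemize}
\item[(i)] the $v_l$ are generic, and each of them is one of the inhomogeneities;
\item[(ii)] all $\xi_k=0$, and $v_1=\dots=v_m=v\in[0,\delta/2)$.
\end{itemize}
\end{proposition}

Lemma~\ref{pert} and Proposition~\ref{limit} are proved in Appendix~\ref{appa}.
Tracing \eqref{DL} over the first or the last line produces a transfer matrix
acting on its eigenvector. By (i) and continuity, we obtain the \emph{reduction
property}: the partial trace of $D$ over its first or last line is the matrix $D$
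of the remaining lines. In particular, $\tr D=1$.

The next relation changes one of the two orders in \eqref{I} and leaves the other
fixed. It is a form of the usual exchange relation for Bethe wave functions.
Tensor factors always stay attached to their lines.

\begin{proposition}\label{exch}
Let line $k$ immediately follow line $j$ in $\prec'$, and let $\prec''$ be obtained
by exchanging them. Then
\begin{equation}
I(\prec,\prec'')\,R_{kj}(v_k-v_j)=\sin(v_k-v_j+\gamma)\,I(\prec,\prec').
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume that the parameters are generic. Put $d=v_k-v_j$ and
compare the $(\tau,\sigma)$ entries. If $\sigma_j=\sigma_k=1$, the integrands
coincide. If just one of $\sigma_j,\sigma_k$ is zero, with variable $z$, cancelling
common factors leaves one of the identities
\begin{align*}
\sin d\,\sin(v_k-z+\gamma)+\sin\gamma\,\sin(v_j-z)&=\sin(d+\gamma)\sin(v_k-z),\\
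\sin d\,\sin(v_j-z)+\sin\gamma\,\sin(v_k-z+\gamma)&=\sin(d+\gamma)\sin(v_j-z+\gamma).
\end{align*}
If both are zero, they carry consecutive variables $z,z'$, and
\[
\frac{\sin(v_k-z)\sin(v_j-z'+\gamma)-\sin(v_j-z)\sin(v_k-z'+\gamma)}
{\sin(z-z'+\gamma)}=\sin d.
\]
So the difference of the two integrands is antisymmetric in $z,z'$, because of the
determinant. For generic parameters these variables can be given the same contour,
and the difference integrates to zero.
\end{proof}

Finally, we need to know that the edge densities are not random.

\begin{proposition}\label{slope}
For $v\in J$ we have $0<p_B(v)<1$. When $v_1=\dots=v_m=v$, the entries
$D_{\sigma\sigma}$ form a probability distribution under which
$m^{-1}\sum_l\sigma_l\to p_B(v)$ in probability as $m\to\infty$.
\end{proposition}

The proof is in Appendix~\ref{appb}.

\section{From the density matrix to local statistics}

To prove Theorem~\ref{main} we show that the numbers \eqref{prob} are
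probabilities, that they are consistent, and that the stated slopes occur. In the
first two steps we give the columns and rows generic parameters close to $v_-$ and
$v_+$. Each vertex then carries the matrix $R(v_{\rm row}-v_{\rm column})$, which
is invertible and has positive weights. The conclusions pass to the limit by
Lemma~\ref{reg}. This includes the ice point, where $R(u)$ itself is singular.

\emph{Positivity.} Let $\mathcal R$ be the product of the $R$-matrices of the
rectangle, so that $\mathcal R_{\sigma\tau}$ is the sum of $w(\omega)$ over
configurations with these external states. Adding the vertices one at a time from
the south-west corner turns $\prec_\tin$ into $\prec_\tout$ by adjacent exchanges.
Put
\[
D^\tin=I(\prec_\tin,\prec_\tin),\qquad D^\tout=I(\prec_\tout,\prec_\tout),\qquad
\mathcal E=\frac{I(\prec_\tin,\prec_\tout)}{\prod a},
\]
where the product runs over the vertices. Proposition~\ref{exch} gives
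$\mathcal E\mathcal R=D^\tin$.

Consider two cylinders whose first $m$ columns are the lines of the rectangle,
arranged from right to left in the orders $\prec_\tin$ and $\prec_\tout$. The other
inhomogeneities vanish. Since all parameters lie in $J$, both transfer matrices at
$\delta/2$ have positive weights. The Yang--Baxter equation gives
$\mathsf t^\tout\mathcal R=\mathcal R\,\mathsf t^\tin$. As $\mathcal R$ is
nonnegative and invertible, we can normalize the positive Perron vectors so that
\[
\Omega^\tout=\mathcal R\Omega^\tin,\qquad
\tilde\Omega^\tin=\tilde\Omega^\tout\mathcal R,\qquad
\tilde\Omega^\tin\Omega^\tin=1.
\]
The matrix $\mathcal E_L=\tr'(\Omega^\tin\tilde\Omega^\tout)$ has nonnegative
entries. By \eqref{inv}, $\mathcal E_L\mathcal R=D_L^\tin$ and
$\mathcal R\mathcal E_L=D_L^\tout$. Proposition~\ref{limit} now shows that
$\mathcal E_L\to\mathcal E$. Thus $\mathcal E$ is nonnegative, and
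\begin{equation}\label{E}
\mathcal E=D^\tin\mathcal R^{-1}=\mathcal R^{-1}D^\tout .
\end{equation}
The numbers $w(\omega)\mathcal E_{\tau\sigma}$ add up to
$\tr(\mathcal E\mathcal R)=1$.

\emph{Consistency.} For an observable $O$, let $\mathcal R_O$ be defined like
$\mathcal R$, with $w(\omega)O(\omega)$ in place of $w(\omega)$. By \eqref{E}, the
expectation of $O$ is
\begin{equation}\label{two}
\tr(D^\tin\mathcal R^{-1}\mathcal R_O)=\tr(D^\tout\mathcal R_O\mathcal R^{-1}).
\end{equation}
Suppose that $O$ depends only on the rectangle with one boundary line removed. Mark
its matrices by primes, and let $\mathcal S$ be the product of the $R$-matrices on
the removed line.

For the top row or the right column, $\mathcal R=\mathcal S\mathcal R'$ and
$\mathcal R_O=\mathcal S\mathcal R_O'$, and the line is last or first in
$\prec_\tin$. So $\mathcal S$ cancels on the left of \eqref{two}, and the reduction
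property gives the expectation in the smaller rectangle. For the bottom row or the
left column, $\mathcal R=\mathcal R'\mathcal S$ and
$\mathcal R_O=\mathcal R_O'\mathcal S$, and the line is first or last in
$\prec_\tout$. The same argument applies to the right of \eqref{two}.

Hence \eqref{prob} defines a measure on the whole lattice. It is translation
invariant because the formula does not involve the position of the rectangle. It is
Gibbs because the factor multiplying $w(\omega)$ depends only on the external
edges.

\emph{Slopes.} The incoming states of a rectangle have the distribution
$D^\tin_{\tau\tau}$. By reduction, those on its south side and those on its west
side have the distributions of Proposition~\ref{slope}, with $v=v_-$ and $v=v_+$.
So the densities of occupied edges in large boxes converge in probability to
$p_B(v_-)$ and $p_B(v_+)$. This determines the slope of the ergodic components. The
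following lemma completes the proof of Theorem~\ref{main}.

\begin{lemma}
For $(s,t)\in(0,1/2)^2$ there are $B>0$ and $|\theta|<\delta-u$ with $p_B(v_-)=s$
and $p_B(v_+)=t$.
\end{lemma}

\begin{proof}
Since the kernel is symmetric and $Z$ is real and even,
\begin{equation}\label{pZ}
\begin{split}
p_B(v)&=\int_{-B/2}^{B/2}Z(x)\,\varphi(\delta/2+\rmi x-v)\frac{\rmd x}{2\pi}\\
&=\int_{-B/2}^{B/2}Z(x)\big[S_{\delta/2-v}(x)+S_{\delta/2+v}(x)\big]
\frac{\rmd x}{2\pi}.
\end{split}
\end{equation}
As $y\to0$, the measure $S_y\,\rmd x/2\pi$ tends to a mass $1/2$ at the origin.
Also $S_\delta(x)=-K(\rmi x)/2$. The equation for $Z$ at $x=0$ thus shows that
$p_B(v)$ extends continuously in $(B,v)$, with $p_B(\pm\delta/2)=1/2$.

By the Neumann series, $Z$ is bounded uniformly in $B$, and it tends locally
uniformly to $\pi/2\gamma$ as $B\to\infty$. By \eqref{S}, the bracket in \eqref{pZ}
has bounded $L^1$ norm, uniformly small tails and total mass $\gamma/\pi$. So
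$p_B\to1/2$ uniformly as $B\to\infty$. As $B\to0$, we have $p_B\to0$ locally
uniformly in $J$.

Take the rectangle $B_0\le B\le B_1$, $|\theta|\le\delta-u$, with $B_0$ small and
$B_1$ large. Its boundary splits into four consecutive arcs:
\begin{itemize}
\item on $\{\theta=u-\delta\}\cup\{B=B_1\}$ we have $p_B(v_-)>s$;
\item on $\{\theta=\delta-u\}$ we have $p_B(v_+)>t$;
\item on $\{B=B_0,\ \theta\ge0\}$ we have $p_B(v_-)<s$;
\item on $\{B=B_0,\ \theta\le0\}$ we have $p_B(v_+)<t$.
\end{itemize}
The Poincar\'e--Miranda theorem gives a solution. It has $|\theta|<\delta-u$
because $s,t<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{asm}]
The ergodic components of $\mu_{B,\theta}$ are Gibbs measures with one common
interior slope. So the first statement follows from Proposition~\ref{shef}.

For $\gamma=\pi/3$, partial fractions give
\[
\ell(z+\tfrac{\rmi\pi}3)+\ell(z-\tfrac{\rmi\pi}3)
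=\frac{\sqrt3}{2\pi(2\cosh z+1)}
=\frac1{4\pi}\varphi\Big(\frac{\delta+\rmi z}2\Big).
\]
By \eqref{pZ}, it follows that
$\mathcal P(B,\theta)+\mathcal P(B,\theta\pm2\pi/3)=p_B(v_\pm)$. Differentiating
the stationary value in Proposition~\ref{shape} shows that
$\nabla\mathfrak h(x,y)$ is the slope of $\mu_{B(x,y),\theta(x,y)}$.

The rest is the standard entropy argument, cf.\ \cite{S}. Consider the random
measure that gives mass $N^{-2}$ to each pair consisting of a point $(i/N,j/N)$ and
the configuration seen from it, continued by empty edges outside the square. By
compactness it converges in law along subsequences. Any limit has the form
$\rmd\zeta\otimes\Xi_\zeta$ with $\zeta\in[0,1]^2$, where the random measures
$\Xi_\zeta$ are translation invariant. By the limit shape theorem, their
expectations $\nu_\zeta$ have slope $\nabla\mathfrak h(\zeta)$ almost everywhere.

Let $\operatorname{Ent}_k$ denote the entropy of the restriction to a $k\times k$
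block. Tile the lattice by such blocks and average over the $k^2$ positions of the
tiling. Subadditivity bounds $\log\#\mathrm{ASM}_N$ by $k^{-2}$ times the sum of
the entropies of all blocks, plus $O(kN)$. Group the blocks according to a
partition of $[0,1]^2$ into small squares and use concavity of entropy. Letting
$N\to\infty$, and then refining the partition, gives
\[
\int e(\nabla\mathfrak h)\,\rmd\zeta\le
k^{-2}\int\operatorname{Ent}_k(\nu_\zeta)\,\rmd\zeta .
\]
As $k\to\infty$, the right side tends to $\int\ent(\nu_\zeta)\,\rmd\zeta$. Since
$\ent(\nu_\zeta)\le e(\nabla\mathfrak h(\zeta))$, equality holds almost everywhere.
Therefore $\nu_\zeta=\mu_{B(\zeta),\theta(\zeta)}$ for almost every $\zeta\in U$.

An ergodic measure is an extreme point of the set of invariant measures, so
$\Xi_\zeta=\nu_\zeta$ almost surely. This proves \eqref{lln}. Finally, the entries
$+1$ and $-1$ alternate in each row, so they have the same density.
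\end{proof}

At the ice point the slopes with $s=1/2$ or $t=1/2$ follow by taking limits in
\eqref{prob}. Indeed, $e$ is continuous and entropy is upper semicontinuous, so the
unique maximizer depends continuously on the interior slope.

We have thus expressed the bulk local statistics of ASMs through the same integral
equation that governs their limit shape. Two limitations remain.
Theorem~\ref{asm} concerns frequencies in macroscopic windows, and not the law at
one prescribed site. For weights other than the ice point, we have not proved that
a Gibbs measure is determined by its slope. Whenever the ergodic Gibbs measure of
the given slope is unique, Theorem~\ref{main} shows that it is given by
\eqref{prob}.

\appendix

\section{Proofs of Lemma~\ref{pert} and Proposition~\ref{limit}}\label{appa}

\begin{proof}[Proof of Lemma~\ref{pert}]
By \eqref{aux},
\[
L\rho_L(\lambda)=\sum_k\varphi(\lambda-\xi_k)+\sum_jK(\lambda-\lambda_j).
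\]
At the unperturbed roots $\lambda^0_j$, Proposition~\ref{cond} gives
$\rho_L\to G(\cdot,0)>0$ uniformly near $\Gamma$ on the line
$\operatorname{Re}\lambda=\delta/2$. It also gives
\[
\limsup_{L\to\infty}\max_j\sum_k
\frac{|K(\lambda_j^0-\lambda_k^0)|}{L\rho_L(\lambda_k^0)}\le|1-2\gamma/\pi|<1.
\]
So the inverse of $\mathcal M/L$ at these roots is bounded in the maximum norm.

Every sine in \eqref{aux} has a holomorphic logarithm when $\lambda$ and the roots
are near $\Gamma$. Impose the equations
\[
L^{-1}\log\fa(\lambda_j)=L^{-1}\log\fa^0(\lambda_j^0),\qquad j=1,\dots,n,
\]
where $\fa^0$ is the unperturbed function. For $H=0$ and $\xi=0$, the Jacobian of
the left side is $\mathcal M/L$. It is Lipschitz in the roots for the maximum norm,
uniformly in $L$. The field adds the constant $H$. The inhomogeneities add a term
which is $O(L^{-1})$, together with its derivative. The contraction principle gives
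the solution, its holomorphic dependence on $H$, its continuity in $\xi$, and both
bounds. The roots are distinct because the right sides are distinct, as $\rho_L>0$
on a segment containing all the $\lambda_j^0$.

By \eqref{slav} below with $Y=X$, the number $\tilde\Omega\Omega$ is a nonzero
multiple of $\det\mathcal M$. So both vectors are nonzero eigenvectors, with a
continuous eigenvalue. For real $H$, join $(H,\xi)$ to zero by a segment. The
Perron eigenvalue is simple along the segment and equals our eigenvalue at zero.
Hence they are equal throughout.
\end{proof}

\begin{lemma}\label{small}
Let all $\xi_k=0$ and $v\in[0,\delta/2)$. There is $q<1$ such that
$\fa(w)=O(q^L)$, uniformly for complex $w$ near $v$ and small $H$. This remains
true if a bounded number of the factors $\sin(w-\lambda_j+\gamma)$ are omitted.
\end{lemma}

\begin{proof}
Put $y=\delta/2-v$. For $\lambda=\delta/2+\rmi x$,
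\[
\left|\frac{\sin(v-\lambda+\gamma)}{\sin(v-\lambda-\gamma)}\right|^2
=\frac{\sin^2(\delta+y)+\sinh^2x}{\sin^2(\delta-y)+\sinh^2x},
\]
and the denominator is bounded away from zero. For $v=0$ the claim follows, since
$\sin w$ is small.

For $v>0$ put
$Q=\sin(v+\gamma)/\sin v=\sin(\delta/2+y)/\sin(\delta/2-y)>1$. If
$\delta\ge\pi/2$, the displayed ratio is at most $1$. If $\delta<\pi/2$, it is at
most $\sin^2(\delta+y)/\sin^2(\delta-y)\le Q^2$, because
$\sin(\eta+y)/\sin(\eta-y)$ decreases in $\eta$. As $n\le L/2$, we get
$|\fa(v)|\le Q^{-L/2}$ at $H=0$. These bounds hold factor by factor, so the
exponential decay survives the stated changes.
\end{proof}

We now prove Proposition~\ref{limit}, following \cite{KMT00}; see \cite{GHS} for
such computations with free spectral parameters. In case (ii), Lemma~\ref{small}
shows that $D_L$ is holomorphic in a fixed polydisc about $(v,\dots,v)$. So is $D$,
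by Lemma~\ref{reg}. It therefore suffices to prove uniform convergence on a small
torus $|v_l-v|=\eta_l$ with distinct radii. Thus in both cases we may take the
$v_l$ distinct.

The operator $T_{\tau\sigma}(v)$ acts on a Bethe vector by the following rule
\cite{KBI,KMT00}. First adjoin $v$ to the set of arguments. If $\sigma=0$, delete
one element $z$, with the first coefficient below. Then, if $\tau=1$, delete one
element $z$, with the second:
\begin{equation}\label{act}
\frac{\alpha(z)\sin\gamma}{\sin(v-z+\gamma)}\prod_wf(w,z),\qquad
\frac{\beta(z)\sin\gamma}{\sin(z-v+\gamma)}\prod_wf(z,w).
\end{equation}
Here $w$ runs over the elements that remain after that deletion, and one sums over
all choices.

Apply this rule to \eqref{DL}. Exactly $m$ elements of
$W=X\cup\{v_1,\dots,v_m\}$ are deleted. Call those of the second kind
$z_1,\dots,z_r$, from last to first. Call those of the first kind
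$z_{r+1},\dots,z_m$, from first to last. Put
\[
E(z)=\alpha(z)\prod_j\sin(\lambda_j-z+\gamma),\qquad
\Pi(z)=\prod_{w\in W\setminus\{z\}}\sin(w-z).
\]
If the products in \eqref{act} also ran over the elements deleted earlier, the
coefficient of $z_i$ would be $E(z_i)F_i(z_i)/\Pi(z_i)$, times $\fa(z_i)$ when
$i\le r$. Removing the extra factors divides by $f(z_i,z_k)$ for each $i<k$. The
total coefficient is therefore
\begin{equation}\label{coef}
\frac{(-1)^{m(m-1)/2}\,\mathcal V(z)}{\prod_{i<k}\sin(z_i-z_k+\gamma)}
\prod_{i\le r}\fa(z_i)\prod_{i=1}^m\frac{E(z_i)F_i(z_i)}{\Pi(z_i)}.
\end{equation}
The factor $F_i$ vanishes at the $v_l$ not yet adjoined. So we may sum over all
$m$-tuples of distinct elements of $W$.

For $Y=\{y_1,\dots,y_n\}$, Slavnov's formula \cite{Sl} reads
\begin{equation}\label{slav}
\begin{gathered}
\tilde{\mathbb B}(X)\mathbb B(Y)=\pm
\frac{\prod_j\beta(\lambda_j)E(y_j)}{\mathcal V(X)\mathcal V(Y)}\det[M_j(y_k)],\\
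M_j(y)=\varphi(\lambda_j-y)-\fa(y)\varphi(y-\lambda_j).
\end{gathered}
\end{equation}
The sign depends only on $n$, and $M_j(\lambda_k)=\mathcal M_{jk}$. Define $g_{kl}$
by $\sum_k\mathcal M_{jk}g_{kl}=M_j(v_l)$, and put
\[
\mathcal N(\lambda_k,l)=-g_{kl},\qquad\mathcal N(v_k,l)=\delta_{kl}.
\]
The columns of $\mathcal N$ span the kernel of the $n\times(n+m)$ matrix
$[M_j(w)]_{w\in W}$. Hence complementary maximal minors of these two matrices are
proportional, up to the sign of the ordering $(Y,z)$ of $W$, where
$Y=W\setminus\{z_1,\dots,z_m\}$. The same sign relates $\mathcal V(W)$ to
$\mathcal V(Y)\mathcal V(z)\prod_{i}\prod_{y\in Y}\sin(z_i-y)$. As a function of
$z$, \eqref{slav} is thus proportional to
$\det[\mathcal N(z_i,l)]\,\mathcal V(z)^{-1}\prod_i\Pi(z_i)/E(z_i)$. Normalizing at
$z=(v_1,\dots,v_m)$ gives
\[
\frac{\tilde\Omega\,\mathbb B(Y)}{\tilde\Omega\Omega}=(-1)^{m(m-1)/2}
\frac{\det[\mathcal N(z_i,l)]}{\mathcal V(v)\mathcal V(z)}
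\prod_{i=1}^m\frac{\Lambda_+(v_i)\Pi(z_i)}{E(z_i)}.
\]
Multiplying by \eqref{coef} and summing, we find
\begin{equation}\label{finite}
(D_L)_{\tau\sigma}=\sum_z\frac{\prod_{i\le r}\fa(z_i)}{\prod_l(1+\fa(v_l))}\,
\frac{\det[\mathcal N(z_i,l)]}{\mathcal V(v)}\,
\frac{\prod_iF_i(z_i)}{\prod_{i<k}\sin(z_i-z_k+\gamma)}.
\end{equation}

In case (i), $\fa(v_l)=0$. In case (ii), it is exponentially small by
Lemma~\ref{small}, even after division by the factors $\sin(v_l-\lambda_j+\gamma)$
that occur in \eqref{slav} and \eqref{finite}. So
$M_j(v_l)=\varphi(\lambda_j-v_l)+o(1)$. By Lemma~\ref{pert}, \eqref{riemann} also
holds for the perturbed roots. The numbers
$G(\lambda_k,v_l)/(L\rho_L(\lambda_k))$ therefore solve the equations for $g_{kl}$
up to $o(1)$. The bound on $\mathcal M^{-1}$ gives
\[
Lg_{kl}=\frac{G(\lambda_k,v_l)}{G(\lambda_k,0)}+o(1)
\]
uniformly in $k$.

Terms of \eqref{finite} with $z_i=v_l$ for some $i\le r$ vanish in the limit. In
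the other terms $\fa(z_i)=-1$ for $i\le r$, and the denominators
$\sin(v_l-z_k+\gamma)$ cancel as in Lemma~\ref{reg}. The remaining factors are
continuous in the root variables. Tuples with repetitions may be included, since
their determinants vanish. By \eqref{riemann}, a sum over roots becomes
$\int_\Gamma$ for $i\le r$ and $-\int_\Gamma$ for $i>r$. The terms $z_i=v_l$ with
$i>r$ are the residues of Lemma~\ref{reg}. This is \eqref{I}, and
Proposition~\ref{limit} is proved.

\section{Proof of Proposition~\ref{slope}}\label{appb}

Reflection in a vertical axis preserves the vertical arrows and replaces the
weights at $\delta/2-\xi$ by those at $\delta/2+\xi$. By \eqref{inv},
Proposition~\ref{limit}(i) and continuity, changing $v$ to $-v$ only reverses the
order of the indices in $D_{\sigma\sigma}$. So it suffices to treat $v\ge0$.

Fix $v\in(0,\delta/2)$, put $\varrho=p_B(0)$, and consider the homogeneous model
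with $u=v$ in \eqref{abc}. Let $\Lambda_{n,L}(H)$ be the Perron eigenvalue of
$\mathsf t(v)$. The Perron vectors at $H=0$ define a translation invariant Markov
measure on the infinite cylinder. Let $\nu$ be a subsequential limit of these
measures as $L\to\infty$.

By Proposition~\ref{limit}(ii), the states under $\nu$ of $m$ consecutive horizontal
edges, one above another, have the distribution $D_{\sigma\sigma}$ at $v$. By the
same proposition and \eqref{inv}, $m$ consecutive vertical edges in a row have that
distribution at $0$. Heights are Lipschitz, so convergence of edge densities in
boxes implies their convergence along segments. It is therefore enough to show that
almost all ergodic components of $\nu$ have slope $(\varrho,p_B(v))$, and that
$0<p_B(v)<1$. This also settles the case $v=0$.

For a translation invariant measure $\nu'$, let $\Phi(\nu')$ be $\ent(\nu')$ plus
the mean logarithm of a vertex weight. It is the average of its values on the
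ergodic components.

\begin{lemma}\label{per}
Let $\nu'$ be ergodic with slope $(s,t)$. There is a sequence with even
$L\to\infty$ and $n/L\to s$ such that, for all real $H$,
\[
\liminf L^{-1}\log\Lambda_{n,L}(H)\ge\Phi(\nu')+Ht.
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and take $k$ large. By the ergodic and Shannon--McMillan
theorems, there is a set of configurations on a $k\times k$ block with total weight
at least $e^{k^2(\Phi(\nu')-\varepsilon)}$ and heights within $\varepsilon k$ of
$sx+ty$. There are at most $2^{4k}$ choices of external edges, so we may assume
that they all have the same external edges.

Choose $L=k+g$ even, with $4\varepsilon k+2\le g\le4\varepsilon k+4$. Let $n$ and
$d$ be integers nearest to $sk+g/2$ and $tk+g/2$. Repeat one block with period $L$
in both directions, with height increments $n$ and $d$ per period. The resulting
heights $h$ are within $\varepsilon k$ of $h_1(x)+h_2(y)$. Here $h_1,h_2$ are
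piecewise linear, have slopes $s,t$ on the blocks, and gain between $g/2-1$ and
$g/2+1$ across each gap.

Faces in different blocks are separated by a gap, and $g/2-1\ge2\varepsilon k$.
Hence, for all faces on which $h$ is defined,
\[
h(x',y')\le h(x,y)+(x'-x)_++(y'-y)_+.
\]
Minimizing the right side over $(x,y)$ extends $h$ to the height function of a
doubly periodic configuration.

On a torus of size $L\times jL$, each of the $j$ blocks can now be replaced by any
member of the set. This bounds $\tr\mathsf t(v)^{jL}$ in the sector $n$ from below.
Letting $j\to\infty$, we obtain
\[
L\log\Lambda_{n,L}(H)\ge k^2(\Phi(\nu')-\varepsilon)-C(L^2-k^2)+LHd,
\]
with $C$ depending only on the weights. Now let $\varepsilon\to0$ and
$k\to\infty$.
\end{proof}

\begin{lemma}\label{lc}
The sequence $\Lambda_{n,L}(0)$ is log-concave in $n$.
\end{lemma}

\begin{proof}
We use stable polynomials, in the way they are used to count orientations
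\cite{CS}. A polynomial is \emph{stable} if it does not vanish when all its
variables lie in the upper half-plane. Give each half-edge a variable that marks an
arrow pointing away from its vertex. A vertex contributes
\[
a(x_Ex_N+x_Wx_S)+b(x_Ex_S+x_Wx_N)+c(x_Ex_W+x_Nx_S).
\]
The Hessian has eigenvalues $a+b+c$, $a-b-c$, $b-a-c$ and $c-a-b$. For $|\Delta|<1$
only the first is positive, so this form is stable \cite{COSW}.

Joining two half-edges means applying $\partial_x+\partial_y$ and setting $x=y=0$.
These operations, products, and identification of variables preserve stability as
long as the result is nonzero \cite{COSW}. Glue a cylinder with $j$ rows, and
identify the remaining variables at each end. We obtain a stable polynomial
$\sum_nP_nx^ny^{L-n}$, where $P_n$ is the sum of the entries of $\mathsf t(v)^j$ in
the sector $n$. Thus $\sum_nP_nx^n$ has only real roots, and $P_n$ is log-concave
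by Newton's inequalities. Finally, $P_n^{1/j}\to\Lambda_{n,L}(0)$.
\end{proof}

By Proposition~\ref{cond} and Lemma~\ref{small}, whenever $n/L\to\varrho$ the
quantity $L^{-1}\log\Lambda_{n,L}(0)$ tends to
\begin{gather*}
\mathcal F(\varrho)=\log a+\int_{-B/2}^{B/2}\chi(x)\,G(\delta/2+\rmi x,0)
\frac{\rmd x}{2\pi},\\
\chi(x)=\frac12\log\frac{\sin^2(\delta/2+v)+\sinh^2x}{\sin^2(\delta/2-v)+\sinh^2x}.
\end{gather*}
The function $\chi$ is positive and strictly decreasing in $|x|$. By
Lemma~\ref{lc}, $\mathcal F$ is concave on $(0,1/2)$.

It is in fact strictly concave. Both $\mathcal F$ and $\varrho$ are real analytic
in $B$, as one sees by rescaling $\Gamma$ in \eqref{G}. If $\mathcal F$ were affine
on an interval, it would be affine everywhere, and $(\mathcal F-\log a)/\varrho$
would be constant. But this ratio is less than $\chi(0)$ and tends to $\chi(0)$ as
$B\to0$.

Let $\kappa$ be the slope of a supporting line of $\mathcal F$ at $\varrho$. For
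any sequence with $n/L\to s\in[0,1]$,
\begin{equation}\label{tan}
\limsup L^{-1}\log\Lambda_{n,L}(0)\le\mathcal F(\varrho)+\kappa(s-\varrho),
\end{equation}
with strict inequality if $s\ne\varrho$. To see this, apply Lemma~\ref{lc} to the
densities $\varrho$, $s$ and a point of $(0,1/2)$ strictly between them.

For the Markov measure on the cylinder, the entropy per row plus the mean
logarithmic weight per row is $\log\Lambda_{n,L}(0)$. Subadditivity of entropy over
blocks gives $\Phi(\nu)\ge\mathcal F(\varrho)$. The mean vertical density of $\nu$
is $\varrho$. So Lemma~\ref{per} at $H=0$ and \eqref{tan} force $s=\varrho$ and
$\Phi(\nu')=\mathcal F(\varrho)$ for almost every ergodic component $\nu'$ of
$\nu$.

It remains to determine $t$. Take any sequence with $n/L\to\varrho$. By
Lemmas~\ref{pert} and~\ref{small}, $L^{-1}\log\Lambda_{n,L}(H)$ is holomorphic and
uniformly bounded in a fixed disc about $H=0$. Its derivative at zero is the
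probability that a horizontal edge is occupied. By Proposition~\ref{limit}, this
tends to $p_B(v)$. Lemma~\ref{per} and Cauchy's estimate now give
\[
\mathcal F(\varrho)+Ht\le\mathcal F(\varrho)+Hp_B(v)+CH^2
\]
for all small real $H$. Hence $t=p_B(v)$.

Finally, if $p_B(v)$ were $0$ or $1$, there would be no turning vertices. The
entropy of $\nu$ would vanish, and $\Phi(\nu)\le\log a$ because $b<a$. This
contradicts $\Phi(\nu)\ge\mathcal F(\varrho)>\log a$, and completes the proof.

\end{document}
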